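\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\de}{\delta}
\newcommand{\De}{\Delta}
\newcommand{\ga}{\gamma}
\newcommand{\Om}{\Omega}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\sF}{\mathsf F}
\newcommand{\sv}{\mathsf v}
\newcommand{\wt}{\widetilde}
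\newcommand{\wh}{\widehat}
\newcommand{\Id}{\mathbf 1}

\begin{document}

\title[Kakeya compression and local smoothing]{Kakeya compression and local smoothing for analytic families of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study analytic families of curves in $\R^n$ with one curve through each point in each direction, such as geodesics and the curves of a H\"ormander phase. Our first result is a dichotomy in $\R^3$: either some Kakeya set of the family lies in a surface, or every Kakeya set has Hausdorff dimension greater than $2$. As a consequence, Nikodym sets have dimension greater than $2$ on every analytic Riemannian $3$-manifold. Our second result concerns the average $\cA$ over the curves. For $2<p<\infty$, the local smoothing estimate
$$\|\cA P_\la f\|_p\lesssim \la^{-1/p-\e}\|f\|_p$$
holds for some $\e>0$ if and only if the family has no totally geodesic hypersurface.
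\end{abstract}

\maketitle

\section{Introduction}

How tightly a family of curves can be packed is tied to how much regularity is gained by averaging over the curves. Let $n=d+1\ge3$, and consider the curves
$$\ga_z(s)=(s,G(z,s))\in\R^n,$$
where $z$ lies in an open set $U\subset\R^{2d}$ and $s$ lies in an open interval. Throughout the paper $G$ is real analytic, a prime denotes $\partial_s$, and
\begin{equation}\label{nondeg}
\det\partial_z(G,G')\neq0 .
\end{equation}
So, locally, one curve passes through each point in each direction. For a smooth compactly supported amplitude $a$, let
$$\cA f(z)=\int f(\ga_z(s))\,a(z,s)\,ds .$$
With $P_\la$ the Littlewood-Paley projection to $|\xi|\sim\la\ge 1$, one looks for estimates
\begin{equation}\label{general}
\|\cA P_\la f\|_{L^p(\R^{2d})}\lesssim\la^{-\alpha}\|f\|_{L^p(\R^n)} .
\end{equation}

The classical $L^2$ theory and interpolation give $\alpha=1/p$ for $p\ge2$. In $\R^3$ this exponent is borderline for two problems. It shows that Kakeya sets have dimension at least $2$, and nothing more. It also just fails to bound the maximal function over one of the four parameters. For straight lines $\alpha=1/p$ is optimal, because a hyperplane contains too many lines. We show that this is the only kind of obstruction.

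\begin{definition}
A \emph{totally geodesic pair} $(S,W)$ consists of a hypersurface $S\subset\R^n$ and a connected analytic submanifold $W\subset U$ of codimension two, such that $\ga_z(I)\subset S$ for all $z\in W$ and some fixed open interval $I$.
\end{definition}

By \eqref{nondeg} and a dimension count, $W$ locally consists of all the curves tangent to $S$. For geodesics we recover the usual notion.

\subsection{First result}
Fix an analytic map $\Theta:U\to\R^{2d-2}$. We call a Borel set $K\subset\R^n$ a \emph{Kakeya set} if
$$\Theta\big(\{z: \ga_z\text{ meets $K$ in positive length}\}\big)$$
has positive measure. When $n=3$, one should think of $\Theta(z)$ as the direction of $\ga_z$. The main example comes from an analytic H\"ormander phase $\varphi(y,\xi)$ on $\R^3\times\R^2$. There the curves are $\{y:\nabla_\xi\varphi(y,\xi)=\omega\}$, we take $z=(\xi,\omega)$ and $\Theta(z)=\xi$, and \eqref{nondeg} is the curvature condition.

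For lines in $\R^3$, Kakeya sets have dimension $3$ by Wang and Zahl \cite{WZ}. Bourgain \cite{B91} discovered that curved Kakeya sets can lie in a surface, which is known as Kakeya compression, and that generic phases behave better. Sufficient conditions for dimension greater than $2$ were later found in \cite{So99,Wi,DGGZ,CGGHIW,Na}, among other works. These results require a curvature or contact condition, or a phase of special form. They leave the question of exactly which families have two-dimensional Kakeya sets. We answer it in the analytic category.

\begin{theorem}\label{thmK}
Exactly one of the following holds.
\begin{enumerate}
\item There is a totally geodesic pair $(S,W)$ such that $\Theta|_W$ has full rank at some point. In this case $S$ is a Kakeya set of dimension $n-1$.
\item Every Kakeya set has Hausdorff dimension greater than $n-1$.
\end{enumerate}
In case (2) the dimension is at least $n-1+\e$, with $\e>0$ uniform when $(z,s)$ is restricted to a compact set.
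\end{theorem}

A Borel subset $K$ of a Riemannian manifold is a \emph{Nikodym set} if the geodesics that meet $K$ in positive length cover a set of positive measure. In three dimensions, Sogge \cite{So99} obtained the lower bound $5/2$ for constant curvature and $7/3$ for chaotic curvature. Minicozzi and Sogge \cite{MS} constructed smooth metrics with Nikodym sets of dimension $2$. For analytic metrics no curvature hypothesis is needed.

\begin{corollary}\label{corN}
On every real analytic Riemannian $3$-manifold, every Nikodym set has Hausdorff dimension greater than $2$.
\end{corollary}

\begin{remark}
Our $\e$ depends on the family and is not explicit. Where the works cited above apply, they give explicit exponents. What is new here is that the condition is necessary and sufficient.
\end{remark}

\subsection{Second result}
For curves in the plane, Bourgain's circular maximal theorem \cite{B86} follows from local smoothing \cite{MSS}, and Sogge \cite{So91} identified cinematic curvature as the relevant condition for variable curves. In $\R^3$, the maximal function over dilates of a helix is bounded for $p>3$ \cite{KLO,BGHS2}. That family does not satisfy \eqref{nondeg}. The horizontal circles of the Heisenberg group $\mathbb H^1$ do satisfy it. Their maximal function was treated on radial functions in \cite{BGHS}, and Li, Song, Wang and Wang \cite{LSWW} recently proved that it is bounded exactly for $p>2$. The next theorem says what replaces cinematic curvature under \eqref{nondeg}, in every dimension.

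\begin{theorem}\label{thmLS}
Let $2<p<\infty$. The following are equivalent.
\begin{enumerate}
\item There is no totally geodesic pair.
\item For every amplitude $a$, the estimate \eqref{general} holds for some $\alpha>1/p$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{corM}
Let $n=3$ and write $z=(x,t)\in\R^3\times\R$. If there is no totally geodesic pair, then
$$\big\|\sup_t|\cA f(\cdot,t)|\big\|_{L^p(\R^3)}\lesssim\|f\|_{L^p(\R^3)}\qquad\text{for all }p>2 .$$
\end{corollary}

\begin{remark}
The idea we take from Gan and Wu \cite{GW} is to estimate a square function as a new function with its own geometry. Its low frequencies are controlled by local $L^2$-orthogonality, and its high frequencies by the overlap of planks through the origin. This is a form of the high-low method \cite{GSW,GWZ,GMW}. We use it in Lemma \ref{highlow}, at every stage of an iteration, to rule out curved concentration of frequencies. In Section \ref{sec4} we take the conical square function of $f$, control it by local orthogonality, and apply a second averaging operator to it.

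The broad-narrow division is due to Bourgain and Guth \cite{BG}, and iterating $\cT=\cR^*\cR$ goes back to Christ \cite{Ch} and to \cite{CNSW}. The closest earlier argument is \cite{LSWW}. It also combines multilinear restriction, a square function estimate for three-dimensional cones, and incidences between cells, in the case of the Heisenberg circles.
\end{remark}

The paper is arranged as follows. Section \ref{sec2} states a level set estimate and decomposes the operator. Section \ref{sec3} shows that large values of $\cA f$ come from frequencies near certain planes. Section \ref{sec4} bounds the contribution of those planes. The theorems are proved in Section \ref{sec5}, and the Appendix contains examples.

\section{The reduction to a local model}\label{sec2}

We write $N_r(X)$ for the $r$-neighborhood of $X$. The spectrum of a function is the support of its Fourier transform. For a cube $Q$ of side $r$, let $\chi_Q(x)=(1+\operatorname{dist}(x,Q)/r)^{-100n}$.

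\subsection{Two facts about analytic functions}
The first is \L ojasiewicz's inequality \cite{BM}. If $\Phi_1,\Phi_2$ are analytic on an open set and $\Phi_1$ vanishes wherever $\Phi_2$ does, then on each compact subset $|\Phi_1|^{N}\lesssim|\Phi_2|$ for some $N$. The second is also well known.

\begin{lemma}\label{remez}
Let $\Phi(p,t)$ be a vector-valued function, analytic near $P\times Q$, where $P$ is compact and $Q$ is a closed cube. Put $\|\Phi_p\|=\sup_Q|\Phi(p,\cdot)|$. There is $c>0$ such that, uniformly in $p\in P$ and $\epsilon>0$,
$$\|\Phi(p,\cdot)\|_{C^k(Q)}\lesssim_k\|\Phi_p\|,\qquad|\{t\in Q:|\Phi(p,t)|<\epsilon\|\Phi_p\|\}|\lesssim\epsilon^c .$$
In particular, the supremum over any subset of measure $\gtrsim1$ is comparable to $\|\Phi_p\|$.
\end{lemma}

\begin{proof}
Near each point, $\Phi$ is a combination of finitely many of its Taylor coefficients in $t$, with bounded holomorphic coefficients (see \cite{SS}). Cover $Q$ by finitely many overlapping such neighborhoods. It follows that the functions $\Phi(p,\cdot)/\|\Phi_p\|$ form a precompact set in $C^\infty(Q)$ whose closure consists of nonzero analytic functions. This gives the first bound. It also shows that at each point some derivative of bounded order is $\gtrsim1$, so the second bound is van der Corput's sublevel estimate.
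\end{proof}

\subsection{The parallel frame}
Write $\xi=(\xi_0,\bar\xi)\in\R\times\R^d$. By compactness and partitions of unity, we may suppose that $a$ is supported within $c_0$ of a point $(z^0,s^0)$ and that the spectrum of $f$ lies in $B(\la\xi^0,c_0\la)$. Here $c_0$ is small, depending on $(z^0,s^0,\xi^0)$. If $\xi^0\cdot\ga'_{z^0}(s^0)\ne0$, then $\cA f$ is negligible by integration by parts. Otherwise, after an affine change of coordinates, $s^0=0$ and $\bar\xi^0=e_1$. Fix a short compact interval $I_0$ centered at $0$, of dyadic length.

Let $E_0=(\partial_zG)^T$, a $2d\times d$ matrix. By \eqref{nondeg}, $(E_0,E_0')$ is invertible, so $E_0''=E_0M_0+E_0'M_1$ for some matrices $M_0,M_1$. Solve $\sF'=-\frac12M_1\sF$ with $\sF(z,0)$ the identity, and put $E=E_0\sF$. Then $(E,E')$ is invertible and
\begin{equation}\label{jacobi}
E''=ER
\end{equation}
for an analytic $d\times d$ matrix $R(z,s)$. For $\phi\in J_0=[-\frac12,\frac12]^{d-1}$ we always write $\eta=(1,\phi)$. Define
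$$h(z,s,\phi)=\eta\wedge R(z,s)\eta,\qquad V(z,\phi)=\operatorname{span}\{E(z,0)\eta,E'(z,0)\eta\}.$$
If $h(z,\cdot,\phi)\equiv0$, then $E(z,s)\eta$ stays in the plane $V(z,\phi)$.

A point $p=(z,s,\phi)$ determines the point $y=\ga_z(s)$ and the covector
$$\xi=(-\bar\xi\cdot G',\bar\xi),\qquad\bar\xi=\sF(z,s)\eta,$$
which is normal to $\ga_z$ at $y$. Let $\theta(\xi)=(\xi_0,\xi_2,\dots,\xi_d)/\xi_1\in\R^d$ and $\sv=(G_2',\dots,G_d')$. By \eqref{nondeg}, $(y,\theta,\sv)$ is a second system of analytic coordinates near $p^0=(z^0,0,0)$. We write $\pi(p)=(y,\theta)$. The vector field $\partial_s$ always refers to the first system, and $\partial_\sv$ to the second. Let $\cU$ be a small neighborhood of $p^0$, chosen before $c_0$.

\subsection{The level set estimate}
We treat two cases together.

\emph{Case I}: there is no totally geodesic pair. We put $\cJ\equiv1$.

\emph{Case II}: $\Theta|_W$ nowhere has full rank, for every totally geodesic pair. We put
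$$\cJ(z,\phi)=\det\big(E(z,0)\eta,\,E'(z,0)\eta,\,\nabla\Theta_1(z),\dots,\nabla\Theta_{2d-2}(z)\big).$$
Up to a factor $\sim1$, this is the Jacobian of $d\Theta$ on $V(z,\phi)^\perp$.

\begin{proposition}\label{main}
There is $\e>0$ with the following property. Let $a,f$ be localized as above, with $\|f\|_\infty,\|f\|_2\le1$, and let $Y\subset\{|\cA f|\ge\la^{-\e}\}$. In Case II assume also that
\begin{equation}\label{noncon}
|Y\cap T|\lesssim\la^{-2}|N_{1/\la}(\Theta(T))|\quad\text{for every measurable }T\subset U .
\end{equation}
Then $|Y|\lesssim\la^{-1-\e}\|f\|_2^2$.
\end{proposition}

\subsection{The decomposition}
We may assume that $\la$ is large. Fix $0<\kappa\le1/(100n)$ and a dyadic number $\si\sim\la^{-1/2+\kappa}$. Tile $\R^{2d}$, $I_0$ and $J_0$ by cubes $B$, $I$ and $J$ of side $\si$. Let $\nu=(B,I,J)$ have center $p_\nu=(z_B,s_I,\phi_J)$. Let $\psi_B$ be a bump function equal to $1$ on $B$ and supported in $2B$. Let $\{\varphi_I\}$ and $\{\varphi_J\}$ be smooth partitions of unity, the second of product form. Let $P_\nu$ be the multiplier $\varphi_J(\phi)$, where $\phi$ is defined by $\bar\xi=r\sF(z_B,s_I)(1,\phi)$. Put
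$$\cA_\nu f(z)=\psi_B(z)\int(P_\nu f)(\ga_z(s))\,\varphi_I(s)\,a(z,s)\,ds .$$
We keep only those $\nu$ with $\cA_\nu f\ne0$. They satisfy $B\times I\times J\subset\cU$.

For $\theta\in\si\mathbb Z^d$, let $f_\theta$ be a smooth Fourier restriction of $f$ to the conical region $\{|\theta(\xi)-\theta|\le C\si\}$, with multiplier equal to $1$ there. A \emph{cell} is a pair $(Q,\theta)$, where $Q$ belongs to a tiling of $\R^n$ by $\si$-cubes. We identify it with a $\si$-cube in $(y,\theta)$-space. The conical square function $\sum_\theta|f_\theta|^2$ is resolved into the energies
$$e(Q,\theta)=\int\chi_Q|f_\theta|^2 .$$
Plancherel's theorem and local $L^2$-orthogonality (\cite[\S5.1]{GW}, which applies since $\la\si\ge\si^{-1}$) give
\begin{equation}\label{orth}
\sum_{Q,\theta}e(Q,\theta)\lesssim\|f\|_2^2,\qquad\sum_\theta e(Q,\theta)\lesssim\si^n\|f\|_\infty^2 .
\end{equation}

Let $(Q_\nu,\theta_\nu)$ be the cell containing $\pi(p_\nu)$, and let $e_\nu$ be its energy. Define $u_\nu$ to be a smooth Fourier restriction of $\cA_\nu f_{\theta_\nu}$ to the $C\la\si$-neighborhood of the segment
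\begin{equation}\label{segment}
\{rE(z_B,s_I)\eta_J:r\sim\la\}.
\end{equation}
Then $\|u_\nu-\cA_\nu f\|_\infty\lesssim_N\la^{-N}\|f\|_2$. Indeed, on the relevant support the phase $\xi\cdot\ga_z(s)$ has $s$-derivative $\xi\cdot\ga'_{z_B}(s_I)+O(\la\si)$, and its $z$-gradient is within $O(\la\si)$ of \eqref{segment}. Outside the two cutoffs, each integration by parts gains $(\la\si^2)^{-1}\sim\la^{-2\kappa}$.

\begin{lemma}\label{pieces}
Let $\cE_B=\sum_{I,J}\|u_{(B,I,J)}\|_2^2$.
\begin{enumerate}
\item We have $\|u_\nu\|_2^2\lesssim\si^ne_\nu$ and $\sum_B\cE_B\lesssim\si^2\|f\|_2^2$.
\item We have $\|u_\nu\|_\infty\lesssim\si\min\{\|f\|_\infty,(\la^n\si^de_\nu)^{1/2}\}$.
\item If $\|f\|_\infty,\|f\|_2\le1$, then for dyadic $I_1\subset I_0$ and $J_1\subset J_0$ of sides at least $\si$,
$$\Big\|\sum_{I\subset I_1,\,J\subset J_1}u_{(B,I,J)}\Big\|_\infty\lesssim(\log\la)^d|I_1| .$$
\end{enumerate}
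\end{lemma}

\begin{proof}
On the spectrum of $f$, the multiplier $P_\nu$ acts by an integrable kernel concentrated at scale $(\la\si)^{-1}\le\si$. By Cauchy-Schwarz in $s$, and because $z\mapsto G(z,s)$ is a submersion,
$$\|u_\nu\|_2^2\lesssim\si\cdot\si^d\int_{CQ_\nu}|P_\nu f_{\theta_\nu}|^2\lesssim\si^ne_\nu .$$
Each cell arises from $O(\si^{1-d})$ indices $\nu$, since $\sv\in\R^{d-1}$. With \eqref{orth} this proves (1). Part (2) is Bernstein's inequality, as the spectrum of $f_\theta$ has measure $O(\la^n\si^d)$. For (3), $\sum_{J\subset J_1}\varphi_J$ is a sum of $O((\log\la)^{d-1})$ bump functions adapted to boxes. Each of them gives a multiplier whose kernel has bounded $L^1$ norm.
\end{proof}

For fixed $B$, the spectra of the $u_\nu$ have bounded overlap. So (1) gives, for every $\kappa>0$ and every localized $f\in L^2$,
\begin{equation}\label{L2}
\|\cA f\|_2^2\lesssim\la^{-1+2\kappa}\|f\|_2^2 .
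\end{equation}

\section{Concentration near planes}\label{sec3}

In this section and the next, $\|f\|_\infty,\|f\|_2\le1$. Put $u_B^J=\sum_Iu_{(B,I,J)}$. We call $(B,J)$ \emph{flat} if $\sup_{s\in I_0}|h(z_B,s,\phi_J)|\le\si^{1/2}$. Our goal is the following.

\begin{proposition}\label{conc}
There is a constant $A$, independent of $\kappa$, with the following property. Fix $0<\beta<1/(4A)$ and a dyadic number $w\sim\si^\beta$. On each $B$, outside a set of measure $O(w\cE_B)$,
$$|\cA f|\lesssim w(\log\la)^d+w^{-Ad}\max_{J:\,(B,J)\ \mathrm{flat}}|u_B^J| .$$
\end{proposition}

\subsection{A high-low lemma}
Step 1 below is Mockenhaupt's argument \cite{Mo}, which by itself gives no gain here. The gain comes from splitting the square function by frequency, as in \cite{GW}. One could also deduce the lemma from the much deeper theorem of \cite{GWZ}.

\begin{lemma}\label{highlow}
Let $\Gamma$ be a function on a subinterval of $[-1,1]$ with $|\Gamma|+|\Gamma'|\lesssim1$ and $\Gamma''\sim1$. Partition this interval into intervals $I$ of length $\sim\ell$, and these into intervals $i$ of length $\sim\ell^{4/3}$. Suppose that $v_i\in L^2(\R^3)$ has spectrum within $O(\ell^2)$ of $\{r(1,t,\Gamma(t)):r\sim1,\ t\in i\}$, and that $\|v_i\|_\infty\lesssim|i|$. Then
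$$\int\Big|\sum_iv_i\Big|^4\lesssim\ell^{1/4}\sum_i\|v_i\|_2^2 .$$
\end{lemma}

\begin{proof}
Let $v_I=\sum_{i\subset I}v_i$, $v=\sum_Iv_I$, $g=\sum_I|v_I|^2$ and $\cE=\sum_i\|v_i\|_2^2$. Then $\|v_I\|_\infty\lesssim\ell$ and $\sum_I\|v_I\|_2^2\lesssim\cE$.

\emph{Step 1: passing to the square function.} Suppose $\zeta_0(1,x_1,x_2)$ is in the spectrum of $v_Iv_{\tilde I}$, and let $t,\tilde t$ be the centers of $I,\tilde I$. Then $(x_1,x_2)$ is within $O(\ell)$ of a chord:
$$|x_2-\Gamma(t)-\Gamma[t,\tilde t\,](x_1-t)|\lesssim\ell .$$
The divided difference $\Gamma[t,\tilde t\,]$ has $\tilde t$-derivative $\sim1$. So for given $I$ there are $O(\min\{\ell^{-1},|x_1-t|^{-1}\})$ choices of $\tilde I$. Summing over $I$ and applying Plancherel to $v^2$, we get
\begin{equation}\label{mock}
\int|v|^4\lesssim\ell^{-1}\log(1/\ell)\int g^2 .
\end{equation}
Now write $g=g_{low}+g_{high}$, using a smooth frequency cutoff at radius $\ell^{4/3}$.

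\emph{Step 2: the low part.} The product $v_i\overline{v_j}$ contributes to $g_{low}$ only if $\operatorname{dist}(i,j)\lesssim\ell^{4/3}$. Hence $\|g_{low}\|_\infty\lesssim\sum_i\|v_i\|_\infty^2\lesssim\ell^{4/3}$. Since $\|g_{low}\|_1\lesssim\cE$, we obtain $\int|g_{low}|^2\lesssim\ell^{4/3}\cE$.

\emph{Step 3: the high part.} For $\zeta=(\zeta_0,\zeta_1,\zeta_2)$ let
$$\Phi_\zeta(t)=\zeta_2-\Gamma'(t)\zeta_1-(\Gamma(t)-t\Gamma'(t))\zeta_0 .$$
If $\zeta$ is in the spectrum of $|v_I|^2$, then $|\Phi_\zeta|\lesssim\ell^2$ on $I$. If also $|\zeta|\gtrsim\ell^{4/3}$, this forces $|\zeta_0|+|\zeta_1|\gtrsim\ell^{4/3}$. Since $\Phi_\zeta'(t)=\Gamma''(t)(t\zeta_0-\zeta_1)$, the set $\{|\Phi_\zeta|\lesssim\ell^2\}$ then has length $O(\ell^{1/3})$. So $\zeta$ lies in $O(\ell^{-2/3})$ of these spectra, and
$$\int|g_{high}|^2\lesssim\ell^{-2/3}\sum_I\int|v_I|^4\lesssim\ell^{4/3}\cE .$$
Inserting both bounds in \eqref{mock} completes the proof.
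\end{proof}

\subsection{One step}
We need a class of functions that is preserved by rescaling.

\begin{definition}
A \emph{system} of thickness $\De$ and energy $\cE$ consists of the following.
\begin{enumerate}
\item A matrix $\wt R=D^{-1}R(z,\cdot)D$ with $\sup_{I_0}|\wt R|\lesssim1$, where $D$ is a constant invertible matrix. We let $\wt E$ solve $\wt E''=\wt E\wt R$ with $(\wt E,\wt E')(0)$ the identity.
\item Functions $u_\tau\in L^2(\R^{2d})$, additive under subdivision, indexed by dyadic boxes $\tau=I\times J\subset I_0\times J_0$. The sides of $I$ and $J$ are at least $\De$ and may differ. The spectrum of $u_\tau$ lies within $O(\De)$ of $\{r\wt E(s)\eta:r\sim1,\ (s,\phi)\in\tau\}$.
\end{enumerate}
We require $\|u_{I\times J}\|_\infty\le|I|$, and $\sum\|u_\tau\|_2^2\le\cE$ for every family of disjoint boxes. We write $u=u_{I_0\times J_0}$, $u_I=u_{I\times J_0}$ and $u^J=u_{I_0\times J}$.
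\end{definition}

Let $b$ solve $b''=\wt Rb$. Every linear functional of $\wt R$, of $b$, or of $b\wedge b'$ is a constant multiple of a member of one compact analytic family, built from $R$ and the solutions of $b''=Rb$. So Lemma \ref{remez} applies to all of these with constants independent of $D$. In particular $\wt R$ is bounded in every $C^k$.

\begin{lemma}\label{onestep}
There is a constant $A$, depending only on $R$, with the following property. Let $w$ be small and dyadic, and take a system with $\De\le w^A$. Outside a set of measure $O(w\cE)$ we have
$$|u|\lesssim w+\max_J|u^J| ,$$
where $J$ runs over the dyadic cubes of side $w$ such that $\sup_{I_0}|\eta_J\wedge\wt R\eta_J|\lesssim w$.
\end{lemma}

\begin{proof}
Let $m=2d$. We use the scales
$$\rho=w^{A_0},\qquad\ell=\rho^{72},\qquad\mu=\ell^{6m},\qquad\De=w^A,$$
with $A_0$ a large integer and $A$ much larger. A \emph{cap} is a box $\tau$ with all sides $\mu$. Tile $\R^m$ by cubes $Q$ of side $1/\mu$. We call a cap \emph{significant} for $Q$ if $\|\chi_Qu_\tau\|_\infty\ge\mu^{d+1}$. The other caps contribute $O(\mu)$ on $Q$ in total.

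The tangent space of the cone $\{r\wt E(s)\eta\}$ at $(s,\phi)$ is
\begin{equation}\label{tangent}
\wt E(s)\R^d+\R\,\wt E'(s)\eta .
\end{equation}
We call $Q$ \emph{broad} if there are significant caps $\tau_1,\dots,\tau_m$, not necessarily distinct, and unit normals $n_j$ to the cone at their centers, such that $|\det(n_1,\dots,n_m)|\ge\mu^{1/2}$.

\emph{Broad cubes.} Let $q=2/(m-1)$. We recall the multilinear restriction theorem \cite[Theorem 1.16 and Lemma 2.2]{BCT}. Let $\Sigma_j$ be the graph, over a bounded part of $e_j^\perp$, of a function with small $C^2$ norm. If $F_j$ has spectrum in $N_\De(\Sigma_j)$, then
\begin{equation}\label{bct}
\int_{B_{1/\De}}\prod_{j=1}^m|F_j|^q\lesssim_\epsilon\De^{\frac m{m-1}-\epsilon}\prod_{j=1}^m\|F_j\|_2^q .
\end{equation}
The same holds, with an extra factor $\mu^{-C}$, when the spectra are within $O(\De)$ of the parts of the cone over $\tau_1,\dots,\tau_m$. To see this, cut each spectrum into cubes of side $\mu^2$. Near a point $\xi^j$ of the cone in such a cube, the cone lies in a hypersurface of bounded curvature with normal $\tilde n_j=n_j+O(\mu)$ at $\xi^j$. In the coordinates $\tilde n_k\cdot(\xi-\xi^j)/\mu^2$, $1\le k\le m$, this hypersurface is a graph over $e_j^\perp$ with $C^2$ norm $O(\mu)$. The cutting and the change of variables cost only powers of $\mu$.

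We apply this to $F_j=\psi\,u_{\tau_j}(\cdot+x_j)$. Here $x_j$ is arbitrary, and $\psi$ is a Schwartz function adapted to a ball of radius $1/\De$, with spectrum in $B(0,\De)$. The pieces of $F_j$ over intervals $I$ of length $\De$ are almost orthogonal, and each is $O(\De)$ in size. Hence $\|F_j\|_2^2\lesssim\De^{1-m}$, and so $\prod_j\|F_j\|_2^q\lesssim\De^{-1}\sum_j\|F_j\|_2^2$. Summing over the balls gives
\begin{equation}\label{broad}
\int_{\R^m}\prod_{j=1}^m|u_{\tau_j}(x+x_j)|^q\,dx\lesssim\mu^{-C}\De^{1/m}\cE .
\end{equation}
If $\tau$ is significant for $Q$, then Bernstein's inequality and $|u_\tau|\le1$ give $\mu^{d+1}\lesssim\int\chi_Q|u_\tau|^q$. Multiply these inequalities for $\tau_1,\dots,\tau_m$, integrate over the broad cubes, and sum over the $\mu^{-C}$ choices of caps. By \eqref{broad}, the broad cubes have total measure $O(\mu^{-C}\De^{1/m}\cE)$. This is $O(w\cE)$ if $A$ is large.

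\emph{Narrow cubes.} Suppose $Q$ is not broad. Choose unit normals at significant caps one at a time, each as far as possible from the span of the previous ones. We find a unit vector $e$ whose inner product with every such normal is at most $\mu^{1/(2m)}=\ell^3$. Write
$$e=\wt E(s)b_0(s)+\wt E'(s)b(s).$$
Differentiating gives $b_0=-b'$ and $b''=\wt Rb$. Also $|b|+|b'|\sim1$. By \eqref{tangent},
\begin{equation}\label{graph}
|b(s)\wedge\eta|\lesssim\ell^3\quad\text{whenever $(s,\phi)$ lies in a significant cap.}
\end{equation}
Let $\omega=b\wedge b'$. There are two cases.

\emph{Flat case: $\sup|\omega|\le w^2$.} There is an interval of length $\sim1$ on which $|b|\sim1$. On it the direction of $b$ varies by $O(w^2)$, so $|\eta_*\wedge b|\lesssim w^2$ there for some unit vector $\eta_*$. By Lemma \ref{remez}, $\|\eta_*\wedge b\|_{C^2(I_0)}\lesssim w^2$. Since $b''=\wt Rb$, we get $|\eta_*\wedge\wt R\eta_*|\lesssim w^2$ on that interval. By Lemma \ref{remez} again, this holds on all of $I_0$.

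Only $O(1)$ dyadic intervals $I$ of length $w$ meet $\{|b|<w\}$. Over the other intervals, \eqref{graph} shows that the significant caps satisfy $|\eta\wedge\eta_*|\lesssim w$. So they lie over $O(1)$ cubes $J$ of side $w$, each of the kind allowed in the lemma. Subtract these $u^J$ from $u$. What remains is a sum of insignificant caps and of $O(1)$ terms $\pm u_I$, $\pm u_{I\times J}$ with $|I|=w$. It is $O(w)$ on $Q$, as required.

\emph{Curved case: $\sup|\omega|>w^2$.} By Lemma \ref{remez}, the set $\{|\omega|\le2\rho\}$ has length $O(w)$ if $A_0$ is large. Cut $I_0$ into intervals $I_*$ of length $\rho^3$. Those that meet $\{|\omega|<\rho\}$ contribute $O(w)$ to $u$. Fix one of the others, with center $s_*$. On it $|b|\gtrsim\rho$.

Let $c=\wt Eb$. In the basis $(\wt E,\wt E')$ we have
$$c=(b,0),\qquad c'=(b',b),\qquad c''=(2\wt Rb,2b').$$
Therefore $|c\wedge c'\wedge c''|\gtrsim|b||\omega|\gtrsim\rho^2$. Choose a linear map $\Lambda:\R^m\to\R^3$ of norm $O(\rho^{-2})$ that sends $c,c',c''$ at $s_*$ to the standard basis. On $I_*$, the curve $\Lambda c$ is $O(\rho)$-close in $C^2$ to $(1,s-s_*,(s-s_*)^2/2)$. So it is a multiple $\sim 1$ of $(1,t,\Gamma(t))$, with $dt/ds\sim1$ and $\Gamma''\sim1$.

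For a significant cap over $I_*$, \eqref{graph} gives $b=b_1\eta+O(\ell^3)$, where $b_1$ is the first coordinate of $b$. Hence $|b_1|\gtrsim\rho$ and $b_1(s)/b_1(s_*)\sim1$. It follows that $b_1(s_*)\Lambda$ maps the spectrum of the cap to within $O(\rho^{-3}\ell^3)=O(\ell^2)$ of $\{r(1,t,\Gamma(t)):r\sim1\}$.

Let $\psi_Q$ be a Schwartz function adapted to $Q$, with $|\psi_Q|\ge1$ on $Q$ and spectrum in $B(0,\mu)$. For $i\subset I_*$ of length $\ell^{4/3}$, let $v_i=\psi_Q\sum u_\tau$, summed over the significant caps above $i$. Then $v_i=\psi_Qu_i+O(\mu)$, so $\|v_i\|_\infty\lesssim|i|$. Apply Lemma \ref{highlow} on each affine subspace parallel to the range of $\Lambda^T$, and integrate. By orthogonality,
$$\Big|\Big\{\Big|\sum_{i\subset I_*}v_i\Big|\ge w|I_*|\Big\}\Big|\lesssim(w\rho^3)^{-4}\ell^{1/4}\sum_{\tau\text{ above }I_*}\|\psi_Qu_\tau\|_2^2 .$$
We have $(w\rho^3)^{-4}\ell^{1/4}\le w$. So the union of these sets, over all $I_*$ and all cubes $Q$ in the curved case, has measure $O(w\cE)$. Outside it, $|u|\lesssim w$ on those cubes.
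\end{proof}

\subsection{Proof of Proposition \ref{conc}}
Fix $B$, and write $E,R$ for their values at $z_B$. Let $u^J$ denote the sum of the $u_\nu$ over a dyadic cube $J$, divided by $C(\log\la)^d$. Suppose $J$ has side $\de=w^j\ge\si w^{-A}$ and
\begin{equation}\label{good}
\sup_{I_0}|\eta_J\wedge R\eta_J|\lesssim\de .
\end{equation}
This is trivially true for $j=0$. Define
$$D(\eta_1,\bar\eta)=(\eta_1,\eta_1\phi_J+\de\bar\eta),\qquad L=(E(0)D,E'(0)D).$$
By \eqref{good}, $\wt R=D^{-1}RD$ is bounded. Also $\wt E=L^{-1}ED$ and $\|L^{-1}\|\lesssim\de^{-1}$. Apply $(\la L)^{-1}$ to the frequencies. By \eqref{segment} and Lemma \ref{pieces}, the pieces of $u^J$ become a system of thickness $\si/\de\le w^A$. Up to the Jacobian, which affects measures in the same way, its energy is $O(\sum\|u_\nu\|_2^2)$, summed over the $\nu$ above $J$.

Lemma \ref{onestep} now bounds $|u^J|$ by $O(w)$ plus a constant times $\max|u^{J'}|$, over certain subcubes $J'$ of side $w\de$. For these, $\wt R\tilde\eta$ is a multiple of $\tilde\eta=D^{-1}\eta_{J'}$ plus an error $O(w)$ with first coordinate zero. The map $D$ shrinks this error by $\de$, so $J'$ satisfies \eqref{good} at scale $w\de$.

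We iterate until $\de<\si w^{-A}$. This takes $O(1/\beta)$ steps, so all constants stay bounded. At each step the exceptional sets have total measure $O(w\cE_B)$. A final cube consists of at most $w^{-Ad}$ cubes of side $\si$. These are flat, because $\si w^{-A}\lesssim\si^{3/4}$. \qed

\section{The square function on phase space}\label{sec4}

\begin{proposition}\label{phase}
There is $0<c_1\le1/4$, independent of $\kappa$, with the following property. Call a flat pair $(B,J)$ \emph{transverse} if $|\cJ(z_B,\phi_J)|\ge\si^{c_1}$. Then for $\alpha\ge\si^{1/8}$,
$$\sum_{(B,J)\ \mathrm{transverse}}|\{|u_B^J|\ge\alpha\}|\lesssim\alpha^{-4}\si^{2+c_1}\|f\|_2^2 .$$
\end{proposition}

The proof uses a second averaging operator, which acts on functions of $(y,\theta)$:
$$\cR H(z,\phi)=\int H(\pi(z,s,\phi))\,\Id_\cU(z,s,\phi)\,ds .$$

\subsection{Chains}
A \emph{move} translates $\sv$ in the coordinates $(y,\theta,\sv)$, and then translates $s$ in the coordinates $(z,s,\phi)$. It has $d$ parameters. Let $\Psi_k(p,t)$, $t\in\R^{kd}$, be the result of $k$ moves starting from $p$. Put $N=3d+1$ and $\Psi=\Psi_N$. Fix a small cube $\mathsf Q\subset\R^{Nd}$ centered at $0$, so that $\Psi$ is analytic for $t$ near $\mathsf Q$ and $p$ near $p^0$. We take $\cU$ so small that all chains inside $\cU$ have parameters in $\mathsf Q$.

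For each pair $i<j$ of the $d$ coordinates of $\theta$, let $\pi_{ij}=(y,\theta_i,\theta_j)\in\R^{n+2}$. Let $\Xi(p,t)$ be the vector that consists of $h(\Psi(p,t))$ and all the minors of size $n+2$ of the matrices $\partial_t(\pi_{ij}\circ\Psi)$.

\begin{lemma}\label{geom}
If $\Xi(p,\cdot)\equiv0$, then $\cJ(p)=0$. In Case I this means that $\Xi(p,\cdot)$ never vanishes identically.
\end{lemma}

\begin{proof}
The maximal rank of $t\mapsto\Psi_k(p,t)$ is nondecreasing in $k$ and at most $3d$. So it is the same for $k$ and $k+1$, for some $k<N$. Near a point of maximal rank, the image of $\Psi_k(p,\cdot)$ is an analytic manifold $\cO$. The fields $\partial_s$ and $\partial_\sv$ are tangent to $\cO$, since otherwise one more move would raise the rank. By hypothesis $h=0$ on $\cO$, and no $\pi_{ij}|_\cO$ is a submersion at any point. We will show that $\cJ=0$ on an open subset of $\cO$. Then $\cJ(\Psi_k(p,t))=0$ for all $t$ by analyticity, and we set $t=0$.

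\emph{Step 1.} Call a nonzero tangent vector of $\cO$ \emph{vertical} if $dz=0$ and $ds=0$ on it. We claim that some point of $\cO$ has no vertical vector. Pass to an open subset on which $y|_\cO$ has constant rank. Locally $\cO$ is the product of a manifold $\cO'$ in $(y,\theta)$-space and an open set of $\sv$. We have $dy(\partial_s)=(1,G')$, and as $\sv$ varies these vectors span $\xi^\perp$. So the rank is $d$ or $n$.

If the rank is $d$, then $y(\cO)$ is a hypersurface with normal $\xi$. So $\theta$ is a function of $y$, and there is no vertical vector.

If the rank is $n$, then $T\cO'\cap\ker dy$ has dimension at most one. Otherwise some $\pi_{ij}$ would be a submersion. Normalize $\xi_1=1$. A vertical vector gives a nonzero element of $T\cO'\cap\ker dy$ with $d\xi\cdot(1,G')=0$. This $d\xi$ is determined up to a scalar by the point of $\cO'$, and it is not a multiple of $\xi$. So the equation fails for some $\sv$, and the claim follows.

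\emph{Step 2.} Near such a point, $\cO=\{(z,s,\phi(z)):z\in Z,\ s\in I\}$ for an analytic submanifold $Z\subset U$ and an interval $I$. On $Z$ consider the one-forms
$$\zeta_s=(E(z,s)\eta(z))\cdot dz=\bar\xi\cdot dG .$$
Since $h=0$, \eqref{jacobi} gives $\zeta_s''=\chi\zeta_s$ for a scalar function $\chi(z,s)$. So $\cD=\ker\zeta_s\cap\ker\zeta_s'$ does not depend on $s$, and $\cD=TZ\cap V^\perp$. In particular $\dim\cD\le2d-2$.

Let $H_s\subset TZ$ be the space of dimension $d-1$ spanned by the fields $\partial_\sv$ at $(z,s,\phi(z))$. These fields fix $y$ and the direction of $\xi$. So on $H_s$ we have
$$dG=0,\qquad\bar\xi\cdot dG'=0,\qquad d\bar\xi\parallel\bar\xi .$$
The first two relations give $H_s\subset\cD$. Since $d\zeta_s=\sum_jd\bar\xi_j\wedge dG_j$, the first and third give
\begin{equation}\label{kernel}
d\zeta_s(X_1,X_2)=0\qquad\text{for }X_1\in H_s,\ X_2\in\cD .
\end{equation}
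By \eqref{nondeg}, $H_{s_1}\cap H_{s_2}=0$ for nearby $s_1\ne s_2$. Hence $\cD=H_{s_1}\oplus H_{s_2}=V^\perp$.

\emph{Step 3.} For $X_1,X_2\in\cD$, let $\varpi(s)=d\zeta_s(X_1,X_2)$. From $d\zeta_s''=\chi\,d\zeta_s+d\chi\wedge\zeta_s$ we get $\varpi''=\chi\varpi$. If $X_1\in H_{s_1}$ and $X_2\in H_{s_2}$, then $\varpi(s_1)=\varpi(s_2)=0$ by \eqref{kernel}. A solution with two distinct nearby zeros vanishes identically. Writing $\cD=H_{s_1}\oplus H_{s_3}=H_{s_2}\oplus H_{s_4}$ with four distinct points, we conclude that $d\zeta_s$ vanishes on $\cD$ for all $s$.

By the Frobenius theorem, each point of $Z$ lies on an integral manifold $W$ of $\cD$, of dimension $2d-2$. The differential of $(z,s)\mapsto\ga_z(s)$ on $W\times I$ is annihilated by $\xi$. It has rank $d$, because $\cD\cap\ker dG=\{dG=0,\ \bar\xi\cdot dG'=0\}$ has dimension $d-1$. So the image is locally a hypersurface $S$, and $(S,W)$ is a totally geodesic pair with $T_zW=V(z,\phi(z))^\perp$. In Case I this is a contradiction. In Case II it gives $\cJ(z,\phi(z))=0$.
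\end{proof}

\begin{lemma}\label{chain}
There is $0<c_2\le1/4$ with the following property. Let
$$\cB=\{(z,\phi):\sup\nolimits_{s\in I_0}|h(z,s,\phi)|\le2\si^{1/2},\ |\cJ(z,\phi)|\ge\si^{c_2}\}.$$
If $\Om$ is a bounded measurable set in $(y,\theta)$-space and $|\pi_{ij}(\Om)|\lesssim\si^{1/2}$ for all $i<j$, then
$$\int_\cB(\cR\Id_\Om)^2\lesssim\si^{c_2}|\Om| .$$
\end{lemma}

\begin{proof}
The function $p\mapsto\int_{\mathsf Q}|\Xi(p,t)|^2dt$ is analytic. By Lemma \ref{geom} and \L ojasiewicz's inequality, $\sup_t|\Xi(p,t)|\gtrsim|\cJ(p)|^{N_0}$ on $\cU$ for some $N_0$. Let $\epsilon=\si^{c_3}$ with $c_3$ small, and suppose $c_2N_0\le c_3/2$.

Let $\cT=\cR^*\Id_\cB\cR$. This is a positive semidefinite operator on $L^2$. If $\cT^N\Id_\Om(y,\theta)\ne0$, then there is $p=(z,s,\phi)\in\cU$ with $\pi(p)=(y,\theta)$ and $(z,\phi)\in\cB$. Writing out the integrals,
$$\cT^N\Id_\Om(y,\theta)\lesssim\big|\{t\in\mathsf Q:|h(\Psi(p,t))|\le2\si^{1/2},\ \pi(\Psi(p,t))\in\Om\}\big| .$$
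By Lemma \ref{remez}, $|\Xi(p,t)|\ge\epsilon^2$ outside a set of $t$ of measure $O(\epsilon^c)$. At the remaining $t$ in the set above, $h$ is much smaller than $\epsilon^2$. So one of the minors is $\gtrsim\epsilon^2$.

On a ball of radius $c\epsilon^2$ around such a point, $\pi_{ij}\circ\Psi$ and the complementary $t$-coordinates form a diffeomorphism with Jacobian $\gtrsim\epsilon^2$. We need $O(\epsilon^{-C})$ such balls. Hence, for $c_3$ small,
$$\cT^N\Id_\Om\lesssim\epsilon^c+\epsilon^{-C}\si^{1/2}\lesssim\epsilon^c .$$
By the spectral theorem and Jensen's inequality,
$$\langle\cT\Id_\Om,\Id_\Om\rangle\le\langle\cT^N\Id_\Om,\Id_\Om\rangle^{1/N}|\Om|^{1-1/N}\lesssim\epsilon^{c/N}|\Om| .$$
It remains to take $c_2\le cc_3/N$.
\end{proof}

\subsection{Proof of Proposition \ref{phase}}
Take $c_1=c_2/2$. By Lemma \ref{pieces}(2), the indices $\nu$ with $e_\nu<\si^{n+3/2}$ contribute $O(\la^{n\kappa}\si^{1/4})$ to $u_B^J$. This is much smaller than $\alpha$. By \eqref{orth}, the other energies lie in $O(\log\la)$ dyadic ranges $e_\nu\sim e$. Fix one range, and let $u^J_{B,e}$ be the corresponding part of $u_B^J$. With $\alpha_1=\alpha/(C\log\la)$, it suffices to bound the sets $\{|u^J_{B,e}|\ge\alpha_1\}$.

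Suppose that $M$ cells occur in this range, and let $\Om$ be the $C\si$-neighborhood of their union. By \eqref{orth}, $Me\lesssim\|f\|_2^2$, and each $Q$ occurs in $O(\si^{-3/2})$ of the cells. Therefore
$$|\Om|\lesssim M\si^{2d+1},\qquad|\pi_{ij}(\Om)|\lesssim\si^{-3/2}\si^2=\si^{1/2}.$$

Call a transverse pair $(B,J)$ \emph{rich} if $|u^J_{B,e}|\ge\alpha_1$ somewhere. Since $\|u_\nu\|_\infty\lesssim\si$, a rich pair involves $\gtrsim\alpha_1/\si$ intervals $I$. So $\cR\Id_\Om\gtrsim\alpha_1$ on $B\times J$. Also $B\times J\subset\cB$ and $|B\times J|=\si^{3d-1}$. By Lemma \ref{chain}, the number of rich pairs is $O(\alpha_1^{-2}\si^{c_2}\si^{2-d}M)$.

By orthogonality and Lemma \ref{pieces}(1), $\|u^J_{B,e}\|_2^2\lesssim\si^{n-1}e=\si^de$. Chebyshev's inequality now gives
$$\sum_{(B,J)\ \mathrm{transverse}}|\{|u^J_{B,e}|\ge\alpha_1\}|\lesssim\alpha_1^{-4}\si^{2+c_2}Me\lesssim\alpha_1^{-4}\si^{2+c_2}\|f\|_2^2 .$$
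The logarithms are absorbed because $c_1<c_2$. \qed

\section{Proofs of the main results}\label{sec5}

\subsection{Proof of Proposition \ref{main}}
Let $w\sim\si^\beta$ and $\alpha=w^{Ad+1}$. Choose $\beta$ so small that Proposition \ref{conc} applies, $\alpha\ge\si^{1/8}$, and $\alpha^{-4}\si^{c_1}\le w$. Then take $\kappa=\e=\beta/(100n)$.

By Proposition \ref{conc} and Lemma \ref{pieces}(1), we may remove from $Y$ a set of measure $O(w\si^2\|f\|_2^2)$ so that each remaining point lies in some $B$ and satisfies $|u_B^J|\ge\alpha$ for a flat pair $(B,J)$. By Proposition \ref{phase}, the transverse pairs also account for measure $O(w\si^2\|f\|_2^2)$. In Case I there are no other flat pairs.

In Case II, let $(B,J)$ be flat and not transverse. By \eqref{jacobi} and Gronwall's inequality, $E(z_B,s)\eta_J$ stays within $O(\si^{1/2})$ of $V=V(z_B,\phi_J)$. So $|u_B^J|$ is locally constant on plates $T$ of size $\la^{-1}$ along $V$ and $L=\la^{-1}\si^{-1/2}$ along $V^\perp$. Precisely, $|u_B^J|^2$ is bounded by its convolution with a normalized, rapidly decaying weight adapted to such a plate.

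On $T\cap B$, the map $\Theta$ differs by $O(\si L)=O(\la^{-1})$ from an affine map with linear part $d\Theta(z_B)$. Hence
$$|N_{1/\la}(\Theta(T\cap B))|\lesssim L^{2d-2}\big(|\cJ(z_B,\phi_J)|+(\la L)^{-1}\big)\lesssim L^{2d-2}\si^{c_1}.$$
By \eqref{noncon}, $|Y\cap B\cap T|\lesssim\si^{c_1}|T|$, and therefore $\int_{Y\cap B}|u_B^J|^2\lesssim\si^{c_1}\|u_B^J\|_2^2$. So these pairs account for measure $O(\alpha^{-2}\si^{2+c_1}\|f\|_2^2)$.

Altogether $|Y|\lesssim\si^{2+\beta}\|f\|_2^2\lesssim\la^{-1-\e}\|f\|_2^2$. \qed

\subsection{Proof of Theorem \ref{thmK}}
Clearly (1) excludes (2). Suppose (1) fails, so that we are in Case II. By countable subadditivity, we may restrict $(z,s)$ to a compact set. Choose $a\ge0$ equal to $1$ there.

We first claim that for some $0<\e_1<1$ and all $f$ with $\|f\|_\infty,\|f\|_2\lesssim1$,
\begin{equation}\label{image}
|\Theta(\{|\cA P_\la f|\ge\la^{-\e_1}\})|\lesssim\la^{1-\e_1}\|f\|_2^2 .
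\end{equation}
It suffices to treat each of the finitely many localized pieces. Choose a maximal collection of points $z_1,\dots,z_M$ in the level set such that the $\Theta(z_i)$ are $\la^{-1}$-separated. Let $Y$ be the union of the disjoint balls $B(z_i,c\la^{-1-\e_1})$. The gradient of $\cA P_\la f$ is $O(\la)$, so $|\cA P_\la f|\gtrsim\la^{-\e_1}$ on $Y$. The separation gives \eqref{noncon}. By Proposition \ref{main},
$$M\la^{2-2d}\lesssim\la^{2+2d\e_1}|Y|\lesssim\la^{1-\e+2d\e_1}\|f\|_2^2 .$$
This proves \eqref{image} with $\e_1=\e/(2d+1)$.

Suppose a Kakeya set $K$ has dimension less than $d+\e_1/2$. There is a set $X$ of curves with $|\Theta(X)|>0$, each of which meets $K$ in length at least some fixed $c>0$. Cover $K$ by balls of arbitrarily small dyadic radii $r$, with $\sum r^{d+\e_1/2}\le1$. By pigeonholing there are a large $k$ and a set $X_k\subset X$, with outer measure $|\Theta(X_k)|\gtrsim k^{-2}$, such that the following holds. The union $K_k$ of the balls of radius $\de=2^{-k}$ meets each $\ga_z$, $z\in X_k$, in length $\gtrsim k^{-2}$. Note that $|K_k|\lesssim\de^{1-\e_1/2}$.

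Choose $f\ge\Id_{K_k}$ with spectrum in $B(0,1/\de)$, such that $\|f\|_\infty\lesssim1$ and $\|f\|_1\lesssim\de^{1-\e_1/2}$. Then $\cA f\gtrsim k^{-2}$ on $X_k$. By Bernstein's inequality, the frequencies below $\de^{-1/(4n)}$ contribute $O(\de^{1/4})$. So each $z\in X_k$ satisfies $|\cA P_\la f(z)|\gtrsim k^{-3}\gg\la^{-\e_1}$ for some dyadic $\la$ with $\de^{-1/(4n)}\le\la\lesssim\de^{-1}$. By \eqref{image},
$$k^{-2}\lesssim\sum_\la\la^{1-\e_1}\de^{1-\e_1/2}\lesssim\de^{\e_1/2}.$$
This is false for large $k$. \qed

\subsection{Proof of Corollary \ref{corN}}
Let $K$ be a Nikodym set. By a countable decomposition, we may assume that the geodesics belong to a small analytic family, parametrized by $z\in\R^4$, with two properties. In one chart they are curves $\ga_z$ satisfying \eqref{nondeg}, and they meet $K$ in positive length. In a second chart their continuations are transverse to the level surfaces of the first coordinate, and they cover a set of positive measure. This set is measurable because $K$ is Borel.

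By Fubini's theorem, they cover a set of positive area in some level surface $\Sigma$. Let $\Theta(z)$ be the point where the geodesic crosses $\Sigma$. Then $K$ is a Kakeya set for $\Theta$.

Let $(S,W)$ be a totally geodesic pair. The map that sends $z\in W$ and a time to the corresponding point of the geodesic has rank at most $2$ on an open set. By analyticity this holds at all times. The geodesics are transverse to $\Sigma$, so $\Theta|_W$ has rank at most $1$. Thus alternative (2) of Theorem \ref{thmK} holds. \qed

\subsection{Proofs of Theorem \ref{thmLS} and Corollary \ref{corM}}
That (2) implies (1) is shown in Appendix \ref{slab}. Assume (1). We may replace $f$ by its restriction to a large fixed ball, since the rest contributes $O(\la^{-N}\|f\|_p)$. Let $F$ be a subset of this ball. Apply Proposition \ref{main} to each localized piece of $cP_\la\Id_F$, with $Y$ the whole level set. Combining it with \eqref{L2}, we get for some $\e>0$
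$$\int|\cA P_\la\Id_F|^4\lesssim\la^{-2\e}\int|\cA P_\la\Id_F|^2+\la^{-1-\e}|F|\lesssim\la^{-1-\e}|F| .$$
We interpolate this restricted estimate with the trivial $L^\infty$ bound and with \eqref{L2}, taking $\kappa$ small depending on $p$. This gives \eqref{general} with some $\alpha>1/p$ for $2<p<4$ and for $4<p<\infty$. Another interpolation gives $p=4$.

For the corollary, use $\sup_t|g|^p\lesssim\int|g|^{p-1}|\partial_tg|\,dt$ with $g=\cA P_\la f(x,\cdot)$. The operator $\la^{-1}\partial_t\cA P_\la$ is a finite sum of operators of the same kind. Hence
$$\big\|\sup_t|\cA P_\la f|\big\|_p\lesssim\la^{1/p-\alpha}\|f\|_p ,$$
which is summable over dyadic $\la$. The low frequencies, and the case $p=\infty$, are trivial. \qed

\appendix
\section{Examples}

\subsection{}\label{slab}
Let $(S,W)$ be a totally geodesic pair. Take $a\ge0$ supported near a point of $W\times I$ and positive at that point. Let $f$ be the indicator function of the $\de$-neighborhood of a compact piece of $S$. Then $\|f\|_p\sim\de^{1/p}$. Also $\cA f\gtrsim1$ on the $c\de$-neighborhood of a piece of $W$, which has measure $\sim\de^2$. The frequencies below $c/\de$ contribute only $O(c)$ to $\cA f$. So \eqref{general} implies $\de^{2/p}\lesssim\de^{\alpha+1/p}$, that is, $\alpha\le1/p$.

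\subsection{}
Both alternatives of Theorem \ref{thmK} occur. For lines in $\R^3$, with $\Theta$ the direction, the totally geodesic surfaces are planes, and $\Theta|_W$ has rank one. So local smoothing fails, but alternative (2) holds. In Bourgain's example \cite{B91},
$$G=(\omega_1+s\xi_2+s^2\xi_1,\ \omega_2+s\xi_1),\qquad\Theta=\xi .$$
The curves with $\omega_1=0$ and $\omega_2=\xi_2$ lie in the surface $G_1=sG_2$. This is alternative (1).

\subsection{}
Finally we check that the horizontal circles in $\mathbb H^1$ have no totally geodesic pair. So Corollary \ref{corM} contains the single-scale form of the theorem of \cite{LSWW}, for which $p>2$ is sharp. The circles are
$$\{(y,y_3)\in\R^2\times\R:|y-x|=t,\ y_3=x_3+x\wedge y\}.$$
Let $X_\alpha=\cos\alpha\,(\partial_1-y_2\partial_3)+\sin\alpha\,(\partial_2+y_1\partial_3)$. In terms of planar arclength, the velocity of a circle is $X_\alpha-t\partial_3$, with $\dot\alpha=1/t$. Since $(\alpha,t)$ parametrizes the directions, \eqref{nondeg} holds.

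A vertical cylinder contains at most a one-parameter family of these circles. So we may suppose that $S=\{\Phi=0\}$ with $\Phi=y_3-\varphi(y)$. Differentiating twice along the circles in $S$ gives $X_\alpha\Phi=t$ and
$$(X_\alpha\Phi)(X_\alpha^2\Phi)+X_{\alpha+\pi/2}\Phi=0 .$$
At some point of $S$ the second identity holds for an interval of $\alpha$, and hence for all $\alpha$. Choose $\alpha$ with $X_\alpha\Phi=0$. Then $X_{\alpha+\pi/2}\Phi=0$ as well, so all horizontal derivatives of $\Phi$ vanish at this point. This contradicts $t>0$.

\begin{thebibliography}{99}

\bibitem{BGHS} D. Beltran, S. Guo, J. Hickman and A. Seeger, \emph{The circular maximal operator on Heisenberg radial functions}, arXiv:1912.11718.

\bibitem{BGHS2} D. Beltran, S. Guo, J. Hickman and A. Seeger, \emph{Sharp $L^p$ bounds for the helical maximal function}, Amer. J. Math. 147 (2025).

\bibitem{BCT} J. Bennett, A. Carbery and T. Tao, \emph{On the multilinear restriction and Kakeya conjectures}, Acta Math. 196 (2006), 261--302.

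\bibitem{BM} E. Bierstone and P. Milman, \emph{Semianalytic and subanalytic sets}, Publ. Math. IH\'ES 67 (1988), 5--42.

\bibitem{B86} J. Bourgain, \emph{Averages in the plane over convex curves and maximal operators}, J. Analyse Math. 47 (1986), 69--85.

\bibitem{B91} J. Bourgain, \emph{$L^p$-estimates for oscillatory integrals in several variables}, Geom. Funct. Anal. 1 (1991), 321--374.

\bibitem{BG} J. Bourgain and L. Guth, \emph{Bounds on oscillatory integral operators based on multilinear estimates}, Geom. Funct. Anal. 21 (2011), 1239--1295.

\bibitem{CGGHIW} M. Chen, S. Gan, S. Guo, J. Hickman, M. Iliopoulou and J. Wright, \emph{Oscillatory integral operators and variable Schr\"odinger propagators: beyond the universal estimates}, preprint, 2024.

\bibitem{Ch} M. Christ, \emph{Hilbert transforms along curves. I. Nilpotent groups}, Ann. of Math. 122 (1985), 575--596.

\bibitem{CNSW} M. Christ, A. Nagel, E. M. Stein and S. Wainger, \emph{Singular and maximal Radon transforms: analysis and geometry}, Ann. of Math. 150 (1999), 489--577.

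\bibitem{DGGZ} S. Dai, L. Gong, S. Guo and R. Zhang, \emph{Oscillatory integral operators on manifolds and related Kakeya and Nikodym problems}, Camb. J. Math. 12 (2024).

\bibitem{GW} S. Gan and S. Wu, \emph{Square function estimates for conical regions}, arXiv preprint, 2022.

\bibitem{GMW} L. Guth, D. Maldague and H. Wang, \emph{Improved decoupling for the parabola}, J. Eur. Math. Soc. 26 (2024).

\bibitem{GSW} L. Guth, N. Solomon and H. Wang, \emph{Incidence estimates for well spaced tubes}, Geom. Funct. Anal. 29 (2019), 1844--1863.

\bibitem{GWZ} L. Guth, H. Wang and R. Zhang, \emph{A sharp square function estimate for the cone in $\R^3$}, Ann. of Math. 192 (2020), 551--581.

\bibitem{KLO} H. Ko, S. Lee and S. Oh, \emph{Maximal estimates for averages over space curves}, Invent. Math. 228 (2022), 991--1035.

\bibitem{LSWW} W. Li, M. Song, H. Wang and H. Wang, \emph{The circular maximal operator on the first Heisenberg group}, arXiv:2612.20391.

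\bibitem{MS} W. Minicozzi and C. Sogge, \emph{Negative results for Nikodym maximal functions and related oscillatory integrals in curved space}, Math. Res. Lett. 4 (1997), 221--237.

\bibitem{Mo} G. Mockenhaupt, \emph{A note on the cone multiplier}, Proc. Amer. Math. Soc. 117 (1993), 145--152.

\bibitem{MSS} G. Mockenhaupt, A. Seeger and C. Sogge, \emph{Wave front sets, local smoothing and Bourgain's circular maximal theorem}, Ann. of Math. 136 (1992), 207--218.

\bibitem{Na} A. Nadjimzadah, \emph{New curved Kakeya estimates}, preprint, 2025.

\bibitem{So91} C. Sogge, \emph{Propagation of singularities and maximal functions in the plane}, Invent. Math. 104 (1991), 349--376.

\bibitem{So99} C. Sogge, \emph{Concerning Nikodym-type sets in $3$-dimensional curved spaces}, J. Amer. Math. Soc. 12 (1999), 1--31.

\bibitem{SS} E. M. Stein and B. Street, \emph{Multi-parameter singular Radon transforms III: real analytic surfaces}, Adv. Math. 229 (2012), 2210--2238.

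\bibitem{WZ} H. Wang and J. Zahl, \emph{Volume estimates for unions of convex sets, and the Kakeya set conjecture in three dimensions}, arXiv:2502.17655.

\bibitem{Wi} L. Wisewell, \emph{Kakeya sets of curves}, Geom. Funct. Anal. 15 (2005), 1319--1362.

\end{thebibliography}

\end{document}
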